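\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\bf The massive Thirring model is a stability threshold\\ for Dirac solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the integrable massive Thirring model separates stability from instability in the family of Lorentz-invariant cubic Dirac equations on the line. Just on one side of it, the soliton of any nonzero frequency is linearly and orbitally unstable. Just on the other side, it is spectrally stable, and in the middle half of the gap it is orbitally and asymptotically stable under small smooth localized perturbations. On the whole unstable side, apart from a discrete set of couplings, all sufficiently small solitons are unstable, although their Schr\"odinger limit is stable.
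\end{abstract}

\section{Introduction}

The energy of a nonlinear Dirac equation has infinitely many directions of each sign, so it does not decide whether a soliton is stable. Expectations about Dirac solitons come mostly from two special cases. One is the nonlinear Schr\"odinger (NLS) equation, which describes solitons of small amplitude. The other is the integrable massive Thirring model (MTM). Pelinovsky and Shimabukuro \cite{PS} used a higher conservation law of the MTM to prove $H^1$ orbital stability of its solitons near the center of the gap. Stability in $L^2$ throughout the gap \cite{CPS} and asymptotic stability \cite{HLQ} were later derived from integrability as well.

For non-integrable equations with translation invariance, asymptotic stability was proved in \cite{BCu,CoPS} for symmetric perturbations, under spectral hypotheses that are assumed or checked numerically. The one-dimensional result \cite{CoPS} needs a nonlinearity of degree at least five. Boussa\"{\i}d and Comech \cite{BC1} showed that small solitons of Soler-type equations inherit spectral stability from the NLS equation, for a range of powers that omits the cubic one in one dimension.

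We ask how far the two special cases can be trusted. Consider
\begin{equation}\label{NLD}
\left\{\begin{array}{l}
i(u_t+u_x)+v=2|v|^2u+g\,(u\bar v-\bar uv)\,v,\\
i(v_t-v_x)+u=2|u|^2v-g\,(u\bar v-\bar uv)\,u,
\end{array}\right.\qquad g\in\R .
\end{equation}
Up to normalization, and apart from the purely pseudoscalar interaction, these are all the Hamiltonian cubic Dirac equations with Lorentz, gauge and parity symmetry. The MTM is $g=0$, the massive Gross--Neveu (or Soler) model is $g=-1$, and the model of \cite{ABS} is $g=-2$. Numerical evidence of stability for the last two is given in \cite{BeC,ABS}. See \cite{DC} for mixed interactions and \cite{ZZ} for the Cauchy problem.

For $\omega\in(-1,1)$ write $\omega=\cos\vartheta$ and $\kappa=\sin\vartheta$ with $0<\vartheta<\pi$. Define
\begin{equation}\label{profile}
e^{i\phi(x)}=\frac{\cosh(\kappa x-i\vartheta/2)}{\cosh(\kappa x+i\vartheta/2)},\qquad
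h=\cos\phi-\omega=\frac{\kappa^2}{\omega+\cosh 2\kappa x},\qquad w=1+g\sin^2\phi ,
\end{equation}
where $\phi$ decreases from $\vartheta$ to $-\vartheta$. The soliton of (\ref{NLD}) is
\[
\psi=(u,v)=e^{i\omega t}\Psi_\omega,\qquad \Psi_\omega=\sqrt r\,\big(e^{i\phi/2},e^{-i\phi/2}\big),\qquad r=h/w .
\]
It exists for all $\omega$ if $g>-1$, and for $\omega$ near $1$ for every $g$. Its orbit is $\mathcal O=\{e^{i\alpha}\Psi_\omega(\cdot-y):\alpha,y\in\R\}$. We call it \emph{spectrally stable} if the linearized equation has no exponentially growing mode, and \emph{linearly unstable} otherwise. We call it \emph{orbitally unstable} if some solutions whose data tend to $\Psi_\omega$ in the Schwartz space reach a fixed positive $L^2$ distance from $\mathcal O$. Our results are as follows.

\begin{theorem}\label{thm-main}
For every $\omega\in(-1,1)$ there is $g_0>0$ with the following properties.
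\begin{itemize}
\item[(i)] If $-g_0<g<0$ and $\omega\ne0$, the soliton is linearly and orbitally unstable. The growth rate is $c(\omega)|g|^3+O(g^4)$ with $c(\omega)>0$.
\item[(ii)] If $0<g<g_0$, the soliton is spectrally stable.
\item[(iii)] If $0<g<g_0$ and $|\omega|<\frac12$, the soliton is orbitally and asymptotically stable in the following sense. There are $N,C,\eps_0$ such that if $\eps=\|\jp x^2(\psi(0)-\Psi_\omega)\|_{H^N}\le\eps_0$, then the solution exists for $t\ge0$ and
\[
\operatorname{dist}_{H^1}(\psi(t),\mathcal O)\le C\eps,\qquad
\|\psi(t)-\psi_\infty(t)\|_{W^{1,\infty}}\le C\eps\jp t^{-1/2}.
\]
Here $\psi_\infty$ is an exact moving soliton whose frequency, velocity, initial position and initial phase are within $C\eps$ of $(\omega,0,0,0)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-small}
There is a set $\Sigma\subset(-\infty,0)$, finite in every bounded interval, with the following property. For every $g<0$ outside $\Sigma$ there is $\omega_0<1$ such that all solitons with $\omega_0<\omega<1$ are linearly and orbitally unstable. For every $g>0$, all solitons with $\omega$ close enough to $1$ are spectrally stable.
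\end{theorem}

No spectral hypothesis, symmetry of the perturbation or numerical computation is involved. The NLS limit of (\ref{NLD}) is the focusing cubic equation for every $g$, so Theorem \ref{thm-small} shows that this limit does not determine the stability of small Dirac solitons. In particular, all but finitely many of the equations between the Gross--Neveu model and the MTM have unstable small solitons. An exceptional set is to be expected, because at $g=-1$ an additional symmetry keeps the relevant eigenvalue real \cite{BC2}.

The spectral analysis rests on an exact reduction of the linearized problem to two coupled Schr\"odinger equations, which decouple and are solvable when $g=0$. For $g<0$ a bound state leaves the edge of one branch of the continuous spectrum. It lies inside the other branch, whose energy has the opposite sign, and it grows by radiating. We compute the coupling in closed form and find that it never vanishes.

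Edge bifurcations of this kind were studied for the Kerr perturbation of the MTM in \cite{BPZ,KS}, and embedded eigenvalues of negative energy in \cite{CPV}. The closest precedent for Theorem \ref{thm-small} that we know is \cite{BCC}, where a nonlinearity concentrated at a point is perturbed in a way that breaks parity. In our case the coupling is exponentially small in $\kappa$. We detect it near a complex singularity, following the idea of Segur and Kruskal \cite{SK}. The step to orbital instability is Grenier's \cite{Gr}.

In Theorem \ref{thm-main}(iii) the nonlinearity is long range. For the NLS equation, Collot and Germain \cite{CG} treated this difficulty with the distorted Fourier transform. We use modulation as in \cite{BP}, the Lorentz vector field \cite{Kl}, hyperbolic coordinates as in the small data theory of Candy and Lindblad \cite{CL}, and a normal form \cite{Sh}. The soliton converts slow waves of one branch into fast waves of the other, and for this reason we need almost optimal local decay. We obtain it from the method of images and a low-frequency estimate.

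Several questions are left open. For small $g>0$ and $|\omega|>\frac12$ there is an internal mode, and we prove only spectral stability. We do not determine $\Sigma$, and we do not know whether the weight in Theorem \ref{thm-main}(iii) can be removed.

Section 2 contains the reduction. Sections 3 and 4 describe the spectrum for small $g$ and for small $\kappa$. Section 5 proves orbital instability, and Section 6 proves asymptotic stability. Two linear estimates are proved in Appendices A and B.

\section{Reduction of the linearized problem}

Put $\psi=e^{i\omega t}(\Psi_\omega+X_1)$ and $X_2=\bar X_1$. The linearized equation is $X_t=i\cH X$, where
\[
\cH=\operatorname{diag}(D-\omega,\ \omega-\bar D)+\mathcal V(x),\qquad D=i\sigma_3\partial_x+\sigma_1 .
\]
The matrix $\mathcal V$ and its derivatives are $O(e^{-2\kappa|x|})$. The nonreal spectrum of $\cH$ consists of eigenvalues, and growing modes correspond to $\Im\lambda<0$. Set
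\[
E_1=\omega+\lambda,\qquad E_2=\omega-\lambda,\qquad \nu_j=(1-E_j^2)^{1/2},
\]
with $\Re\nu_j>0$ for $\Im\lambda<0$, and extend $\nu_j$ continuously to real $\lambda$. For $\Im\lambda\le0$ we call a pair $(X_1,X_2)$ \emph{outgoing} if it is bounded and $X_j'\pm\nu_jX_j\to0$ as $x\to\pm\infty$. For $\Im\lambda<0$, the nonzero outgoing solutions of $\cH X=\lambda X$ are the eigenfunctions. By the symmetry $\lambda\mapsto-\bar\lambda$, it suffices to consider $\Re\lambda\ge0$.

\begin{theorem}\label{thm-red}
Regard $w$ as a function of $\phi$, and set $W=w/w(\vartheta)$ and
\begin{gather*}
V_1=\frac{(W-1)^2}{W}\cos\phi+hW_{\phi\phi},\qquad V_2=\Big(\frac1W-W\Big)\cos\phi-hW_{\phi\phi},\\
\ell_E=-\partial_x^2+1-E^2-2(E+\omega)h-3h^2 .
\end{gather*}
For $\lambda\neq0$ there is a linear bijection from the solutions of $\cH X=\lambda X$ onto the solutions of
\begin{equation}\label{red}
\ell_{E_1}Y_1=\lambda(V_1Y_1+V_2Y_2),\qquad \ell_{E_2}Y_2=-\lambda(V_2Y_1+V_1Y_2),
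\end{equation}
under which outgoing solutions correspond to outgoing solutions.
\end{theorem}

\begin{proof}
Write $u=\sqrt A\,e^{i\alpha}$ and $v=\sqrt B\,e^{i\beta}$. Let $\cW(r,\phi)=-2r\cos\phi+2r^2w(\phi)$, evaluated at $r=\sqrt{AB}$ and $\phi=\alpha-\beta$. With $\partial_\pm=\partial_t\pm\partial_x$, system (\ref{NLD}) becomes
\[
\partial_+A=\cW_\phi=-\partial_-B,\qquad \partial_+\alpha=-\tfrac12\cW_r\sqrt{B/A},\qquad \partial_-\beta=-\tfrac12\cW_r\sqrt{A/B}.
\]
On the soliton, $\phi'=-2h$, $h'=2h\sin\phi$, $r'=\cW_\phi$ and $\cW_r=2(h-\omega)$.

Consider variations proportional to $e^{i\lambda t}$. Since $\partial_+\delta A+\partial_-\delta B=0$ and $\lambda\ne0$, there is a unique $\xi$ with $\delta A=\xi_x-\xi_t$ and $\delta B=\xi_x+\xi_t$. For $f=\delta\alpha-\delta\beta$ and $\gamma=\delta\alpha+\delta\beta$, the remaining equations are
\[
\xi_{xx}-\xi_{tt}=\cW_{r\phi}\xi_x+\cW_{\phi\phi}f,\qquad
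-\gamma_t=f_x+\cW_{rr}\xi_x+\cW_{r\phi}f,\qquad -\gamma_x=f_t+\cW_r\xi_t/r .
\]
The second equation determines $\gamma$. Substitute $\xi=rp$ and $f=-2hp+wq$, so that $(p,q)=(1,0)$ is the translation mode, and let $\mathcal A=\partial_x^2+2\sin\phi\,\partial_x-\partial_t^2$. Since $2r'-r\cW_{r\phi}=2r\sin\phi$, the first equation becomes
\begin{equation}\label{p-eq}
\mathcal Ap=2(w\cos\phi+hw_{\phi\phi})\,q .
\end{equation}
Elimination of $\gamma$ from the other two gives
\[
wq_{tt}-2\omega p_{tt}=\partial_x\big(2hp_x+wq_x-w'q+2wq\sin\phi\big).
\]
By (\ref{p-eq}) and $w''=2w'\sin\phi+4h^2w_{\phi\phi}$, the right side is $2hp_{tt}+w(q_{xx}+2q_x\sin\phi)$. Hence
\begin{equation}\label{q-eq}
w\,\mathcal Aq=2\lambda^2p\cos\phi .
\end{equation}
We have $\sqrt h\,(\mathcal A\pm2\lambda\cos\phi)\,h^{-1/2}=-\ell_{\omega\pm\lambda}$. Therefore (\ref{p-eq}) and (\ref{q-eq}) are equivalent to (\ref{red}) for $Y_{1,2}=\sqrt h\,(p\mp w(\vartheta)q/\lambda)$.

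The map $X\mapsto(Y,Y')$ is multiplication by a matrix which, together with its inverse, is continuous in $\phi\in[-\vartheta,\vartheta]$ and $\lambda\ne0$. For $\Im\lambda<0$ its limits at $\pm\infty$ match the planes of decaying solutions of the two limiting systems. These planes extend continuously to real $\lambda$. A bounded solution is outgoing exactly when it approaches them, which proves the last assertion.
\end{proof}

The operators $\ell_{\pm\omega}$ are those that occur in \cite[Lemma 1]{PS}. In fact $\ell_E$ is solvable for every $E$. Put $E=\cos\theta$ and $\nu=\sin\theta$. Then
\[
f_\theta(x)=e^{\nu x}\sin\tfrac12(\theta+\phi(x))
\]
solves $\ell_Ef_\theta=0$, because the equation reduces to $(\sin\theta+\sin\phi)\cos\frac{\theta+\phi}2=(\cos\theta+\cos\phi)\sin\frac{\theta+\phi}2$. The Wronskian is $f_\theta'f_{-\theta}-f_\theta f_{-\theta}'=\nu(E-\omega)$. Hence the outgoing kernel of $\cG_E=(E-\omega)\ell_E^{-1}$ is
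\begin{equation}\label{green}
\cG_E(x,x')=\frac{e^{-\nu|x-x'|}}{2\nu}\big(E\cos\phi_--\cos\phi_+-\nu\sin|\phi_-|\big),\qquad \phi_\pm=\frac{\phi(x)\pm\phi(x')}2 .
\end{equation}
It is $O(1+|\nu|^{-1})$ for $\Re\nu\ge0$. If $\nu_1\nu_2\ne0$, the outgoing solutions of (\ref{red}) are the solutions of
\begin{equation}\label{LS}
Y=\cG VY,\qquad \cG=\operatorname{diag}(\cG_{E_1},\cG_{E_2}),\qquad V=\begin{pmatrix}V_1&V_2\\V_2&V_1\end{pmatrix}.
\end{equation}
We study this equation in the norm $\sup e^{-\kappa|x|/2}|Y|$. It preserves parity.

Near a threshold $E=\sigma\in\{1,-1\}$, the kernel (\ref{green}) is the sum of $\sigma\nu^{-1}e_\sigma(x)e_\sigma(x')$ and a kernel holomorphic in $|\nu|<\kappa/4$. Here $e_1=\sin(\phi/2)$ is odd and $e_{-1}=\cos(\phi/2)$ is even. For $\Re\lambda\ge0$, only $E_1$ can be near $1$ and only $E_2$ can be near $-1$. Let $\nu$ be the corresponding $\nu_j$, so that
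\begin{equation}\label{lam}
\lambda=\sqrt{1-\nu^2}-\sigma\omega .
\end{equation}
Let $\mathbf e$ be the vector with $e_\sigma$ in that component and $0$ in the other, and let $\cG^\circ$ be $\cG$ with the pole removed. With the bilinear pairing, (\ref{LS}) becomes
\begin{equation}\label{fesh}
Y=c\,\mathbf e+\cG^\circ VY,\qquad \nu c=\sigma\jp{\mathbf e,VY}.
\end{equation}
This system describes outgoing solutions at $\nu=0$ too. Indeed, pairing (\ref{red}) with $e_\sigma$ then gives the second relation, $\cG^\circ$ gives a bounded particular solution, and $e_\sigma$ spans the bounded solutions of $\ell_\sigma f=0$. If $\|\cG^\circ V\|\le\frac12$, a nonzero solution exists if and only if
\begin{equation}\label{scalar}
\nu=\sigma\jp{\mathbf e,V(1-\cG^\circ V)^{-1}\mathbf e}.
\end{equation}

\section{Spectrum near the Thirring model}

This section proves the spectral statements of Theorem \ref{thm-main}.

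\begin{theorem}\label{thm-spec}
Fix $\omega$ and let $|g|$ be small. If $g<0$ and $\omega\ne0$, then $\cH$ has exactly one eigenvalue with $\Re\lambda\ge0>\Im\lambda$, and $\Im\lambda=-c(\omega)|g|^3+O(g^4)$ with $c(\omega)>0$. If $g>0$, it has none. If $g>0$ and $|\omega|<\frac12$, then
\begin{itemize}
\item[\rm(S)] the only outgoing solutions for $\Im\lambda\le0$ are the gauge and translation modes at $\lambda=0$ and their linear combinations.
\end{itemize}
\end{theorem}

We first compute the coupling between the two branches.

\begin{lemma}\label{lem-fgr}
Let $\omega\ne0$ and $\sigma=-\operatorname{sgn}\omega$. Let $\cos\theta=2\omega-\sigma$ and $\sin\theta=ik$, where $k=2\sqrt{\omega^2+|\omega|}$. Then
$\int h(1-h\cos\phi)\,e_\sigma f_\theta\,dx\neq0$.
\end{lemma}

\begin{proof}
Put $z=e^{i\phi}$, $\tau=e^{i\theta}=2\omega-\sigma-k$ and $m_n=\int e^{ikx}hz^n\,dx$. Integrating $(e^{ikx}hz^n)'$ gives $(n+1)m_{n+1}+(n-1)m_{n-1}=(k+2\omega n)m_n$. In particular,
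\[
km_0=m_1-m_{-1},\qquad 2m_{\pm2}=(2\omega\pm k)m_{\pm1},\qquad 3m_{\pm3}=(4\omega\pm k)m_{\pm2}-m_{\pm1}.
\]
Up to a nonzero factor, our integral is
\[
\int e^{ikx}h\Big(\frac12+\frac\omega2(z+z^{-1})-\frac14(z^2+z^{-2})\Big)\big(\tau z-\sigma\tau-1+\sigma z^{-1}\big)dx
=\frac{1+|\omega|}3\,(\tau m_1+\sigma m_{-1}).
\]
The equality follows by expanding and using the three relations and $k^2=4\omega(\omega-\sigma)$. Since $hz^{\pm1}=\frac12\kappa^2\sech^2(\kappa x\pm i\vartheta/2)$, a shift of the contour gives
\[
m_{\pm1}=\frac{\pi k\,e^{\pm k\vartheta/2\kappa}}{2\sinh(\pi k/2\kappa)} .
\]
Also $-\sigma\tau=e^{\sigma\operatorname{arsinh}k}$. The integral can therefore vanish only if $k\vartheta/\kappa=-\sigma\operatorname{arsinh}k$. This is impossible, because $\vartheta/\kappa\ge1$ and $\operatorname{arsinh}k<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
At $\lambda=0$ outgoing solutions decay, so they form a space of dimension at most two. The two symmetry modes span it. Let $\lambda\ne0$. We have
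\begin{equation}\label{Vexp}
V_1=2gh\cos2\phi+O(g^2h),\qquad V_2=2gh(1-h\cos\phi)+O(g^2h).
\end{equation}
Restrict to functions with the parity of $e_\sigma$. There $\cG_E$ has no pole at $E=-\sigma$, and the homogeneous solution $e_{-\sigma}$ is excluded. Hence (\ref{LS}) has no nonzero solution outside a small fixed neighborhood of the threshold $\sigma$, and inside it (\ref{scalar}) applies. This includes the case $\omega=0$. Since $2h\,dx=-d\phi$, equation (\ref{scalar}) reads
\begin{equation}\label{first}
\nu=\sigma g\int_0^\vartheta(1-\sigma\cos\phi)\cos2\phi\,d\phi+O(g^2)
=-\frac{g\kappa}3(1-\sigma\omega)(1-2\sigma\omega)+O(g^2).
\end{equation}
If $g>0$ and $\sigma\omega<\frac12$, there is no root with $\Re\nu\ge0$. This proves (S).

At the threshold, the energy of the other component is $E'=2\omega-\sigma$. If $\sigma\omega>0$, then $|E'|<1$, and the right side of (\ref{scalar}) is holomorphic and real for real $\nu$. By Rouch\'e's theorem there is exactly one root. It is therefore real, and so is $\lambda$. This completes the case $g>0$.

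It remains to treat $g<0$ and $\sigma\omega<0$. Now $|E'|>1$. Continue $\cG_{E'}$ holomorphically across the real $\lambda$ axis from below. Again there is exactly one root, and $\Re\nu$ is positive and of order $|g|$ by (\ref{first}). Expand (\ref{scalar}) to second order in $V$. The first-order term is real and independent of $\nu$. In the second-order terms we may set $\nu=0$ with an error $O(g^3)$, and then only the term containing $\cG_{E'}$ is nonreal. Since $\cG_{E'}=-\sigma(1+|\omega|)(\ell_{E'}+i0)^{-1}$, we get
\[
\Im\nu=-(1+|\omega|)\Im\jp{V_2e_\sigma,(\ell_{E'}+i0)^{-1}V_2e_\sigma}+O(g^3).
\]
The form $-\Im(\ell_{E'}+i0)^{-1}$ is $\pi$ times the spectral density of $\ell_{E'}$ at $0$. It is positive on every function that is not orthogonal to $f_\theta$. By (\ref{Vexp}) and Lemma \ref{lem-fgr}, $\Im\nu=\Gamma g^2+O(g^3)$ with $\Gamma>0$. Then (\ref{lam}) gives $\Im\lambda=-c(\omega)|g|^3+O(g^4)$ with $c(\omega)>0$. So the root lies in the lower half-plane, where both $\nu_j$ have positive real part, and it is an eigenvalue.
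\end{proof}

\section{Spectrum for small solitons}

We now prove the spectral statements of Theorem \ref{thm-small}. Fix $g\neq0$, let $\omega\to1$, and put $y=\kappa x$. Then $V=O(\kappa^2e^{-2|y|})$, so $\|\cG V\|\lesssim\kappa\max_j(1+|\nu_j|^{-1})$. An outgoing solution thus requires $\lambda=O(\kappa^2)$ or $\lambda=2+O(\kappa^2)$.

In the first case $\Re\nu_2\gtrsim\kappa$, $E_j-1=O(\nu_j^2)$ and $\phi=O(\kappa)$. By (\ref{green}), $\|\cG^\circ V\|=O(\kappa^2)$, and the right side of (\ref{scalar}) with $\sigma=1$ is $O(\kappa^3)$. It is holomorphic in $|\nu|<\kappa/4$ and real for real $\nu$. The only root is therefore real, and there is no growing mode.

In the second case write $\nu_2=\kappa m$ and $\nu_1=ik$, so that $m$ is bounded and $k\to\sqrt8$. The coefficients of (\ref{red}) are rational functions of $h$. For small $h$, real or complex, the system has the form
\begin{equation}\label{two}
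\begin{split}
-Y_1''-k^2Y_1&=O(h)Y_1+O(h)Y_2,\\
-Y_2''+\kappa^2m^2Y_2+4ghY_2&=O(h)Y_1+O(\kappa^2|h|+|h|^2)Y_2 .
\end{split}
\end{equation}
Since $\int h\,dx=O(\kappa)$, the first equation determines an outgoing $Y_1$ of relative size $O(\kappa)$. The second is then an $O(\kappa)$ perturbation, holomorphic in $m$, of
\begin{equation}\label{PT}
-Y_{yy}+m^2Y+2g\sech^2y\ Y=0 .
\end{equation}
For $g>0$ the potential is positive, so (\ref{PT}) has no nonzero outgoing solution with $\Re m\ge0$. Written as in (\ref{fesh}), it is uniformly invertible for bounded $m$. This proves spectral stability for $g>0$.

For $g<0$, equation (\ref{PT}) has the ground state $\sech^ly$ at $m=l$, where $l>0$ and $l(l+1)=-2g$.

\begin{lemma}\label{lem-alt}
Let $g<0$ and let $\kappa$ be small. Then either $\cH$ has an eigenvalue with $\Im\lambda<0$, or (\ref{red}) has a nonzero solution that decays at both ends for some real $m=l+O(\kappa)$.
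\end{lemma}

\begin{proof}
The Dirichlet problem for (\ref{PT}) on $y>0$ is uniquely solvable for $m$ near $l$. By the same perturbation argument, (\ref{two}) has a unique solution on $x>0$ that is outgoing at $+\infty$ and satisfies $Y_1'(0)=0$, $Y_2(0)=1$. Here $k$ is continued holomorphically in $m$. The function $F(m)=Y_2'(0)/\kappa$ is holomorphic and equals $F_0(m)+O(\kappa)$, where
\[
F_0(l)=0,\qquad F_0'(l)=-2l\int_0^\infty\sech^{2l}y\,dy<0 .
\]
Hence there are a zero $m_*$ of $F$ and a real zero $m_r$ of $\Re F$, both equal to $l+O(\kappa)$.

For real $m$ the flux $\Im(\bar Y_1Y_1'-\bar Y_2Y_2')$ is constant. If $Y_1\sim ae^{-ikx}$ at $+\infty$, this gives $\kappa\Im F=k|a|^2$. If $a=0$ at $m_r$, then $F(m_r)=0$, and the even extension of $Y$ is a decaying solution. Otherwise
\[
m_*-m_r=-\frac{i\Im F(m_r)}{F_0'(l)+o(1)}
\]
has positive imaginary part. Then $\lambda=\omega+(1-\kappa^2m_*^2)^{1/2}$ has $\Im\lambda<0$, and the even extension is an eigenfunction.
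\end{proof}

\begin{lemma}\label{lem-inner}
For every $L>0$, only finitely many $g\in[-L,0)$ admit the second alternative of Lemma \ref{lem-alt} along a sequence $\kappa\to0$.
\end{lemma}

\begin{proof}
Put $x=i\pi/(2\kappa)+\xi$ and $s=\kappa^{-1}\sinh\kappa\xi$, so that $h=-(2s^2+(1+\omega)^{-1})^{-1}$. Fix a large $R=R(L)$. In the strip $-\pi/(2\kappa)\le\Im\xi\le-R$ we have $|s|\ge2|\xi|/\pi$. Thus $h$ is small there, and the coefficients of (\ref{red}) are holomorphic and bounded. A solution that decays on the real $x$ axis therefore continues to the strip and decays at both ends of the line $\Im\xi=-R$. On this line, (\ref{two}) reads
\begin{gather*}
-Y_1''-k^2Y_1=O(s^{-2})Y_1+O(s^{-2})Y_2,\\
-Y_2''+\big(\kappa^2m^2+m(m+1)s^{-2}\big)Y_2=O(s^{-2})Y_1+O(\kappa|s|^{-2}+|s|^{-4})Y_2 .
\end{gather*}
The operator on the left of the second equation annihilates $s^{-m}$.

Write the Volterra equations for $y_j=s^mY_j$ with $(y_1,y_2)\to(0,1)$ as $\Re\xi\to+\infty$. Because $|s|$ increases with $\Re\xi>0$, their kernels are bounded by $1/k$ and $|\xi'-\xi|$ respectively. Use the norm $\sup(|\xi y_1|+|y_2|)$ on $\Re\xi\ge R_1$. The block of the Volterra operator from $y_2$ to $y_1$ is bounded, and the other blocks are $O(R_1^{-1}+\kappa|\log\kappa|)$. For large $R_1$ and small $\kappa$, the square of the operator is thus a contraction. We obtain a solution $Y^+$, which spans the solutions decaying on the right. In the same way we obtain $Y^-$ on the left.

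As $\kappa\to0$, the solutions $Y^\pm$ converge, by dominated convergence, to the solutions $Y^\pm_g$ built in the same way for the limiting system. This is (\ref{red}) with
\[
\omega=1,\qquad\lambda=2,\qquad h=-\frac2{4\xi^2+1},\qquad e^{i\phi}=\frac{\xi-i/2}{\xi+i/2},
\]
and $s=\xi$, $m=l$. If $g$ is as in the lemma, then $Y_g^+$ and $Y_g^-$ are proportional. The Volterra series show that $Y_g^\pm$ are analytic in $g\in[-L,0)$. They are also continuous up to $g=0$ and uniformly bounded on their half-lines. So it suffices to show that they are not proportional for small $g<0$.

Suppose they are proportional along a sequence $g\to0$. Then $Y^+_g$ is uniformly bounded on the whole line, decays at both ends, and converges locally to $Y_0^+=(0,\cos(\phi/2))$. Pair the first equation of (\ref{red}) with $f_\theta$, where $\cos\theta=3$ and $k=\sqrt8$. Divide by $g$ and use (\ref{Vexp}). In the limit,
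\[
\int_{\Im\xi=-R}h(1-h\cos\phi)\,e_{-1}f_\theta\,d\xi=0 .
\]
The algebra in Lemma \ref{lem-fgr} applies to this integral with $\omega=1$. Now $he^{\pm i\phi}=-\frac12(\xi\pm i/2)^{-2}$, so $m_{\pm1}=\pi ke^{\pm k/2}$ by residues. We obtain $k=\operatorname{arsinh}k$, which is false.
\end{proof}

Lemmas \ref{lem-alt} and \ref{lem-inner} prove the linear instability in Theorem \ref{thm-small}.

\section{Orbital instability}

The next proposition completes the proofs of Theorems \ref{thm-main}(i) and \ref{thm-small}.

\begin{proposition}
A linearly unstable soliton of (\ref{NLD}) is orbitally unstable.
\end{proposition}

\begin{proof}
In real form, the perturbation in the rotating frame satisfies $\xi_t=\mathcal L\xi+Q(\xi)$, where $Q$ has quadratic and cubic terms. The real parts of the eigenvalues of $\mathcal L$ are bounded. Choose an eigenvalue $\mu$ whose real part exceeds half their supremum. Take an eigenfunction $X$, real if $\mu$ is real. It belongs to the Schwartz space.

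For $j+l\ge2$ the number $j\mu+l\bar\mu$ is in the resolvent set. We can thus solve successively for $X_{jl}\in H^\infty$, starting from $X_{10}=X$ and $X_{01}=\bar X$, so that the real function
\[
\xi^{\rm app}=\sum_{1\le j+l\le n}\delta^{j+l}e^{(j\mu+l\bar\mu)t}X_{jl}
\]
solves the equation with an $H^1$ error $O(a^{n+1})$, where $a=\delta e^{t\Re\mu}\le1$. Each $X_{jl}$ is a Schwartz function, by the exponential decay of $\mathcal V$ and of the free resolvent kernel. Let $\xi$ be the solution with $\xi(0)=\xi^{\rm app}(0)$. While both functions have $H^1$ norm at most $1$, the norm $d=\|\xi-\xi^{\rm app}\|_{H^1}$ satisfies $\dot d\le C_0d+C_na^{n+1}$, with $C_0$ independent of $n$. Take $(n+1)\Re\mu>C_0$. Then $d\lesssim a^{n+1}$ until $a$ reaches a small fixed value $a_0$.

At that time $\xi=2a_0\Re(e^{it\Im\mu}X)+O(a_0^2)$. The vectors $\Re(e^{it\Im\mu}X)$ form a compact set disjoint from $\ker\mathcal L$, which is the tangent plane of $\mathcal O$. So the $L^2$ distance from $\mathcal O$ is at least a constant times $a_0$, however small $\delta$ is.
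\end{proof}

\section{Asymptotic stability}

Here we deduce Theorem \ref{thm-main}(iii) from (S). Replace $(u,v)$ by $\psi=(u,-iv)$, and regard each component as a vector in $\R^2$. Then
\[
\psi_t=A_0\psi+\cN(\psi),\qquad A_0=-\sigma_3\partial_x+J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad A_0^2=\partial_x^2-1 .
\]
The cubic map $\cN$ satisfies $\psi\cdot\cN(\psi)=0$ and, by Lorentz invariance, $\cN'(\psi)\sigma_3\psi=-\sigma_3\cN(\psi)$. For $Z=t\partial_x+x\partial_t$ it follows that
\begin{equation}\label{comm}
(\partial_t-A_0)(Z-\tfrac12\sigma_3)=(Z+\tfrac12\sigma_3)(\partial_t-A_0),\qquad
(Z+\tfrac12\sigma_3)\cN(\eta)=\cN'(\eta)(Z-\tfrac12\sigma_3)\eta .
\end{equation}
Fix a small absolute constant $\delta$, and let $b=\delta/100$ and $N\ge1+2/\delta$. In exponents, $C$ denotes a constant independent of $\delta$. We write $\nabla=(\partial_t,\partial_x)$.

\subsection{Norms and linear estimates}

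Let $\varpi=\sech(\kappa x/10)$. On a time interval $[0,T]$ define
\[
[f]_{j,n}=\sup_{t\le T}\jp t^{-b}\|\jp s^jf(s)\|_{L^2(0,t;H^n)} .
\]
For $t\ge1$ let $K=t^{\delta-1}$, and let $P_t$ be the Fourier multiplier $e^{-k^2/K^2}$. Put
\[
\|f\|_{\sY_t}=\big\|\big(1+|k|^{-1/2}\min(1,t|k|)^{b/2}\big)\hat f\,\big\|_2,\qquad
\|f\|_{\sX_t}=\|f\|_{\sY_t}+t^{b/2}\|P_tf\|_{L^1(-t,t)} .
\]
The norm $\sX_t^*$ is defined like $\sX_t$, with $L^1(\R)$ in place of $L^1(-t,t)$. Clearly
\begin{equation}\label{Y1}
\|f\|_{\sY_t}\le(t/s)^{b/2}\|f\|_{\sY_s}\quad(s\le t),\qquad \|f\|_{\sX^*_t}\lesssim\|f\|_2+t^{b/2}\|f\|_1 .
\end{equation}
Cutting at a frequency $\gamma\in[1/t,1]$ gives
\begin{equation}\label{split}
f=f_1+\partial_xf_2,\qquad\|f_1\|_2\lesssim\gamma^{1/2}\|f\|_{\sY_t},\qquad\|f_2\|_{H^1}\lesssim\gamma^{-1/2}\|f\|_{\sY_t}.
\end{equation}
A source $G$ is \emph{admissible of size $\Lambda$} if, for each $\sigma=\pm1$, it can be written as $G=(\partial_t-i\sigma\jp\partial)B+R$, where $\jp\partial=(1-\partial_x^2)^{1/2}$, the functions $B,R$ vanish for $t\le1$, and
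\[
\|R\|_{\sX_t^*}\le\Lambda t^{b-1},\qquad\|B\|_1\le\Lambda,\qquad\|B\|_2\le\Lambda t^{-3/5}.
\]

Let $\Psi[p]$, with $p=(\Omega,\beta,y,\alpha)$, be the soliton state with frequency $\Omega$, rapidity $\beta$, center $y$ and phase $\alpha$. Exact solitons move by $\dot p=\mathcal X(p)=(0,0,\tanh\beta,\Omega/\cosh\beta)$. The symplectic form $\Im\int\bar\xi\cdot\xi'\,dx$ is nondegenerate on the tangent space at $\Psi_\omega$. Indeed, by parity it pairs only $\Omega$ with $\alpha$ and $\beta$ with $y$. These two pairings are nonzero multiples of $\partial_\omega\int r\,dx=-1/(\kappa w(\vartheta))$ and $\int r\cos\phi\,dx=\kappa+O(g)$. Let $\Pi$ be the symplectic projection onto the tangent space. It commutes with $\cH$, and $\cH$ is nilpotent on its range.

The following two lemmas are proved in the appendices.

\begin{lemma}\label{lem-loc}
Assume (S) at $\omega$. Uniformly in $T$ and for frequencies near $\omega$, the solution of $X_t=i\cH X-\Pi X+F$, $X(0)=0$, satisfies $[\varpi X]_{j,n}\lesssim[\varpi^{-1}F]_{j,n}$ for $j=0,1$ and $0\le n\le N$.
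\end{lemma}

\begin{lemma}\label{lem-free}
Let $I(t)=q(\partial)\int_0^te^{\pm i(t-s)\jp\partial}G(s)\,ds$, with $q$ a smooth symbol of order zero, and let $t\geq 1$.
\begin{itemize}
\item[(a)] $\sup_x\|\partial_x\jp\partial^{-1}I\|_{L^2(0,t)}\lesssim\|G\|_{L^1(0,t;L^2)}$.
\item[(b)] If $G$ is admissible of size $\Lambda$, then $\|I(t)\|_{\sX_t}+\|\jp x\varpi I\|_{L^2(0,t;L^2)}\lesssim\Lambda t^b$.
\item[(c)] If $G=\partial_x(tF_1)+F_2$, then $\|I(t)\|_{\sX_t}\lesssim t^b\big([\varpi^{-1}F_1]_{1,1}+[\jp xF_2]_{1,0}\big)$.
\end{itemize}
\end{lemma}

\subsection{Modulation}

By the implicit function theorem we write $\psi=\Psi[p(t)]+\eta$, with $\eta$ symplectically orthogonal to the tangent space at $p(t)$. Then
\begin{equation}\label{eta}
(\partial_t-A_0)\eta=\cN(\eta)+F,\qquad F=\cN(\Psi+\eta)-\cN(\Psi)-\cN(\eta)-\partial_p\Psi\,(\dot p-\mathcal X).
\end{equation}
Differentiate the orthogonality conditions. The terms linear in $\eta$ cancel, because the linearized flow preserves the symplectic form and the tangent spaces. For small $\|\eta\|_\infty$, and $(\Omega,\beta,y)$ near $(\omega,0,0)$, this and the tame product estimates give
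\begin{equation}\label{mod}
|\dot p-\mathcal X|\lesssim\|\varpi\eta\|_2^2,\qquad\|\varpi^{-1}F\|_{H^n}\lesssim\|\varpi\eta\|_{H^n},\qquad\|\varpi^{-1}F_t\|_2\lesssim\|\varpi\eta\|_{H^1}.
\end{equation}
Put $\zeta=(Z-\frac12\sigma_3)\eta$ and
\[
\cE=[\varpi\eta]_{1,1}+[\varpi\eta]_{0,N}+\sup_{1\le t\le T}t^{-b}\big(\|\eta\|_{H^N}+\|\eta\|_{\sX_t}+\|\zeta\|_{\sX_t}\big).
\]

\begin{proposition}\label{prop-boot}
Let $\|\jp x^2(\psi(0)-\Psi_\omega)\|_{H^N}\lesssim\eps$ with $\eps$ small. Suppose that $|\beta(t)|\le2\eps^{3/2}\jp t^{-3/2}$ on $[0,T]$. Then $\cE\lesssim\eps$ and $|\eta|+|\nabla\eta|\lesssim\eps\jp t^{-1/2}$ on $[0,T]$, uniformly in $T$.
\end{proposition}

The hypothesis on $\beta$ will be arranged by a choice of Lorentz frame. Fix a large $t_0$. On $[0,t_0+2]$, local theory gives $\|\jp x^2\eta\|_{H^N}\lesssim\eps$. By continuity in $T$, we may assume in the proof that
\begin{equation}\label{boot}
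\cE\le\eps^{4/5},\qquad\|\eta\|_\infty\le\eps^{1/2}\jp t^{-1/2},\qquad|\Omega-\omega|+|y|\le\eps^{1/2}.
\end{equation}
Since $|\frac d{dt}\|\varpi\eta\|_2^2|\lesssim\|\varpi\eta\|_2^2$ by (\ref{eta}), we have
\begin{equation}\label{locdec}
\|\varpi\eta(t)\|_2\lesssim\cE\jp t^{b-1},\qquad\int_t^T|\dot p-\mathcal X|\,ds\lesssim\cE^2\jp t^{2b-2}.
\end{equation}
Hence $\Omega-\omega$, $y$ and $\alpha-\Omega(T)t$ are $O(\eps)$. In other words, $\Psi[p(t)]$ stays within $O(\eps)$ of the stationary soliton $\psi_*=e^{i\Omega(T)t}\Psi_{\Omega(T)}$.

\subsection{Pointwise decay}

Let $c=x/t$. Inside the light cone put $\rho=\sqrt{t^2-x^2}$ and
\[
z=\sqrt{t-x}\,\eta_1+i\sqrt{t+x}\,\eta_2\in\C^2,\qquad a=e^{-i\rho}z .
\]
From now on $i$ refers to the complexification of $\R^2$. We regard $a$ as a function of $(t,c)$. In these variables $Z=ct\partial_t+(1-c^2)\partial_c$, and $Z\rho=0$.

\begin{lemma}\label{lem-pt}
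For $t_0\le t\le T$ we have $|\eta|+|\nabla\eta|\lesssim\cE t^{-1/2}$ and
\begin{gather}
\|\eta\|_{H^2(1-|c|\le4t^{-\delta})}\lesssim\cE t^{-3/4},\label{ext}\\
\|t\partial_ta\|_{L^2(dc)}+\|(1-c^2)\partial_ca\|_{L^2(dc)}\lesssim\cE t^b.\label{da}
\end{gather}
Where $1-|c|\ge t^{-\delta}$, we also have
\begin{equation}\label{amp}
|a|\lesssim\cE t^b(|c|+t^{-1})^{1/2}(1-|c|)^{20},\qquad|a|\lesssim\cE(|c|+t^{-1})^{2/5}(1-|c|)^{10}.
\end{equation}
\end{lemma}

\begin{proof}
We have $Zz=\sqrt{t-x}\,\zeta_1+i\sqrt{t+x}\,\zeta_2$. In the variables $(t,c)$, equation (\ref{eta}) becomes
\begin{equation}\label{z}
t\partial_tz+Z\bar z=i\rho z+\rho\big(\sqrt{t+x}\,H_1+i\sqrt{t-x}\,H_2\big),\qquad H=\cN(\eta)+F .
\end{equation}
Here $\|H\|_2\lesssim\cE t^{b-1}$ by (\ref{mod})--(\ref{locdec}). This gives (\ref{da}).

\emph{Near and outside the light cone.} Eliminating $\eta_t$ from $\zeta$ gives
\begin{equation}\label{ell}
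(1-c\sigma_3)\eta_x+cJ\eta=R_0,\qquad\|\jp c^{-1}R_0\|_2\lesssim\cE t^{b-1}.
\end{equation}
Let $t^{-\delta}\le d\le\frac14$. Let $f$ be $\eta$ times a cutoff equal to $1$ for $c\ge1-d$ and to $0$ for $c\le1-2d$. Then
\[
f_2=\frac{1-c}c\,\partial_xf_1,\qquad\partial_xf_2=-\frac c{1+c}\,f_1,
\]
up to errors of size $M=\cE t^{b-1}/d$ in $L^2$. Pair the second relation with $f_1$, integrate by parts and use the first. This yields $\|f_1\|_2^2\lesssim d\|\partial_xf_1\|_2^2+M^2/d$. For any $\theta>0$, interpolation gives
\[
\|\partial_xf_1\|_2\le\theta d^{-1/2}\|f_1\|_2+C_\theta d^{(N-1)/2}\|f_1\|_{H^N}.
\]
Therefore $\|f\|_2\lesssim\cE t^b(d^{(N-1)/2}+d^{-2}t^{-1})$. The case $c<0$ is symmetric. Thus
\[
\|\eta\|_{L^2(1-|c|\le d)}\lesssim\cE t^bd^{1/\delta-2}.
\]
Interpolation with $H^N$ gives (\ref{ext}). Together with (\ref{da}) and Sobolev's inequality, it also gives the first bound in (\ref{amp}) for $|c|\ge\frac34$. For $|c|\le\frac34$ that bound follows from (\ref{da}), because $|a|\lesssim\cE t^{b-1/2}$ at some point with $|x|\le1$ by (\ref{locdec}).

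\emph{Along rays.} Put $Q=\Re(e^{2i\rho}a\cdot a)$. From (\ref{z}) and $\eta\cdot\cN(\eta)=0$,
\[
t\partial_t(|a|^2+cQ)+(1-c^2)\partial_cQ=2\rho^2\eta\cdot F .
\]
Let $d_0=\min(|c_0|,1-|c_0|)\ge s^{-\delta}$ and $t_0\le s\le t\le2s$. Average this identity against a mollifier of width $s^{-1/4}$ centered at $c_0$. The right side is exponentially small. Since $|\partial_c\rho|\gtrsim s^{1-\delta}$, a further integration by parts in $c$ against the phase bounds the averages of $cQ$ and $(1-c^2)\partial_cQ$ by $\cE^2s^{-1/2+C\delta}$. By (\ref{da}), the average of $|a|^2$ differs from $|a(t,c_0)|^2$ by $O(\cE^2s^{-1/8+C\delta})$. Summing over dyadic time intervals, we obtain
\[
|a(t,c_0)|\le|a(s,c_0)|+O(\cE s^{-1/20})\qquad\text{for all }t\in[s,T].
\]
Choose $s=\max(t_0,d_0^{-1/\delta})$. For $t\le s$ we have $t^b\lesssim(d_0+t^{-1})^{-1/100}$, so the first bound in (\ref{amp}) implies the second. The last display extends it to $t\ge s$.

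The bound on $|\eta|$ follows from (\ref{ext}) and (\ref{amp}). For $\eta_x$ we use (\ref{ext}) and (\ref{ell}), noting that $\|R_0\|_{L^\infty(|c|\le1)}\lesssim\cE t^{-3/4}$ by interpolation. For $\eta_t$ we use (\ref{eta}).
\end{proof}

\subsection{The cubic term}

Let $\chi_0(t)$ be a cutoff equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. Let $\chi_\pm(x)$ equal $0$ for $\pm x\le1$ and $1$ for $\pm x\ge2$. Put $G_\pm=\chi_\pm(\chi_0\cN(\eta)+\chi_0'\eta)$.

\begin{lemma}\label{lem-cubic}
The sources $G_\pm$ and $ZG_\pm$ are admissible of size $O(\eps+\cE^3)$.
\end{lemma}

\begin{proof}
Terms supported in $t\le t_0+2$ are $O(\eps)$ in $L^1\cap L^2$. We may therefore insert the factor $\chi_0(t-1)$, which we suppress. By (\ref{comm}),
\[
G_\pm=\tfrac13\chi_\pm\cN'(\eta)\eta,\qquad ZG_\pm=\chi_\pm\cN'(\eta)\zeta-\tfrac12\sigma_3G_\pm+t\chi_\pm'\cN(\eta).
\]
The last term is $O(\cE^3t^{-17/10})$ in $L^1\cap L^2$ by (\ref{amp}). It remains to treat $\chi_\pm\cN'(\eta)f$ for $f\in\{\eta,\zeta\}$. In both cases $\|f\|_{\sX_t}\le\cE t^b$, and $H_f=(\partial_t-A_0)f$ is $O(\cE t^{b-1})$ in $L^2(|x|\ge\sqrt t)$.

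By (\ref{ext}) and (\ref{Y1}), we may also insert a cutoff equal to $1$ for $1-|c|\ge2t^{-\delta}$ and to $0$ for $1-|c|\le t^{-\delta}$. With the cutoffs included,
\[
\chi_\pm\cN'(\eta)=m+e^{2i\rho}n+e^{-2i\rho}\bar n .
\]
The matrices $m$ and $n$ are quadratic in $(a,\bar a)$, with coefficients $(t\pm x)^{-1}$ and $\rho^{-1}$. The third term is conjugate to the second.

\emph{The non-oscillating term.} Lemma \ref{lem-pt} gives $\|m\|_\infty\lesssim\cE^2t^{-1}$ and $K^{-1/2}\|m_x\|_2\lesssim\cE^2t^{-1+b-\delta/2}$. The sum of these two quantities bounds multiplication by $m$ in the norm $\|(K+|k|)^j\hat f\|_2$ for $j=0,1$. By interpolation and duality it does so for $j=-\frac12$. Therefore
\[
\|(1-P_t)(mf)\|_{\sY_t}\lesssim\cE^3t^{b-1}.
\]
Next use (\ref{split}) with $\gamma=K$, so that
\[
[P_t,m]f=[P_t,m]f_1+[\partial_xP_t,m]f_2-P_t(m_xf_2).
\]
The commutator of $m$ with convolution by $\varphi$ maps $L^2$ to $L^1$ with norm at most $\|x\varphi\|_1\|m_x\|_2$. Hence $\|[P_t,m]f\|_1\lesssim K^{-1/2}\|m_x\|_2\|f\|_{\sY_t}\lesssim\cE^3t^{-1}$. Also $\|mP_tf\|_1\lesssim\cE^3t^{b/2-1}$, since $m$ is supported in $|x|\le t$. With (\ref{Y1}), we conclude that $\|mf\|_{\sX_t^*}\lesssim\cE^3t^{b-1}$.

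\emph{The oscillating term for $|c|\lesssim t^{-0.3}$.} Let $\tilde m$ be this part of $e^{2i\rho}n$, cut off smoothly. By (\ref{da}) and the first bound in (\ref{amp}), up to a factor $\cE^2t^{2b}$,
\[
\|\tilde m\|_\infty\lesssim t^{-1.3},\qquad\|\tilde m\|_2\lesssim t^{-0.95},\qquad\|\tilde m_x\|_2\lesssim t^{-1.25}.
\]
Use (\ref{split}) with $\gamma=t^{-0.3}$ and write $\tilde mf=(\tilde mf_1-\tilde m_xf_2)+\partial_x(\tilde mf_2)$. The $L^1\cap L^2$ norm of the bracket, the $H^1$ norm of $\tilde mf_2$, and the $L^1$ norm of $P_t\partial_x(\tilde mf_2)$ are all $O(\cE^3t^{-1.1+3b})$. This suffices.

\emph{The rest of the oscillating term.} Split the rest of $n$ into smooth dyadic pieces $n_\gamma$ supported in $|c|\sim\gamma$, where $t^{-0.3}\lesssim\gamma\le1$. By Lemma \ref{lem-pt},
\begin{equation}\label{ng}
\|n_\gamma\|_\infty\lesssim\cE^2t^{-1}\gamma^{4/5},\quad\|n_\gamma\|_2\lesssim\cE^2t^{-1/2+C\delta}\gamma^{3/2},\quad\|\nabla n_\gamma\|_2\lesssim\cE^2t^{-3/2+C\delta}\gamma^{1/2}.
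\end{equation}
Fix $\sigma$ and let $M=\big(i(2\rho_t-\sigma)+2i\rho_x\sigma_3+J\big)^{-1}$, a function of $c$. The determinant of $M^{-1}$ is $4(\sigma\rho_t-1)$, where $\rho_t=(1-c^2)^{-1/2}$. So $M=O(\gamma^{-2})$. Moreover $M\sigma_3M=O(\gamma^{-3})$, because $(i-J)\sigma_3(i-J)=0$. A derivative $\nabla$ multiplies these bounds by $t^{C\delta}/(t\gamma)$.

For a matrix function $q$ put $\{q\}=e^{2i\rho}qf$ and $\mathcal R[q]=e^{2i\rho}\big(qH_f+(q_t+q_x\sigma_3)f\big)$. The equation for $f$ gives
\[
\{q\}=(\partial_t-i\sigma)\{qM\}+\partial_x\{qM\sigma_3\}-\mathcal R[qM].
\]
Let $q_1=n_\gamma M$ and $q_2=n_\gamma M\sigma_3M$, and apply this identity to $q=n_\gamma$ and then to $q=q_1\sigma_3$. Let $S_\gamma$ be a smooth projection to frequencies $|k|\lesssim\gamma^{3/2}$. We obtain $\{n_\gamma\}=(\partial_t-i\sigma\jp\partial)B_\gamma+R_\gamma'+R_\gamma''$, where
\begin{align*}
B_\gamma&=S_\gamma\big(\{q_1\}+\partial_x\{q_2\}\big),\qquad R''_\gamma=-S_\gamma\big(\mathcal R[q_1]+\partial_x\mathcal R[q_2]\big),\\
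R'_\gamma&=(1-S_\gamma)\{n_\gamma\}+S_\gamma\partial_x^2\{q_2\sigma_3\}+i\sigma(\jp\partial-1)B_\gamma .
\end{align*}
From (\ref{ng}) and $\gamma\gtrsim t^{-0.3}$,
\begin{align*}
\|B_\gamma\|_1&\lesssim\gamma^{-2}\|n_\gamma\|_2\|f\|_2\lesssim\cE^3t^{-0.35+C\delta},\\
\|B_\gamma\|_2&\lesssim\gamma^{-2}\|n_\gamma\|_\infty\|f\|_2\lesssim\cE^3t^{-0.64+b},\\
\|R''_\gamma\|_{L^1\cap L^2}&\lesssim\cE^3t^{-3/2+C\delta}\gamma^{-3/2}\lesssim\cE^3t^{-1.05+C\delta},\\
\|R'_\gamma\|_{\sY_t}&\lesssim\gamma^{-3/4}\|n_\gamma\|_\infty\|f\|_2\lesssim\cE^3t^{b-1}\gamma^{1/20},\\
\|P_tR'_\gamma\|_1&\lesssim K^2\gamma^{-3}\|n_\gamma\|_2\|f\|_2\lesssim\cE^3t^{-3/2}.
\end{align*}
Summation over the $O(\log t)$ dyadic values of $\gamma$ finishes the proof. In the fourth line the sum is geometric.
\end{proof}

\subsection{Proof of Proposition \ref{prop-boot}}

Put $\hat\eta=\chi_0\eta$, and define $\hat F$ by $(\partial_t-A_0)\hat\eta=G_++G_-+\hat F$. Up to $O(\eps)$ terms on a bounded time interval, $\hat F$ obeys the bounds (\ref{mod}). By (\ref{boot}), the size in Lemma \ref{lem-cubic} is $O(\eps)$, and
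\begin{equation}\label{GN}
\|G_\pm\|_{L^1(0,t;H^N)}\lesssim\eps\jp t^b.
\end{equation}

\emph{Images.} Let $U_\pm$ solve $(\partial_t^2-\partial_x^2+1)U_\pm=G_\pm(t,x)-G_\pm(t,-x)$ with zero data. We drop the subscript. The functions $U$ and $U_t$ are odd, and $\|\varpi f\|_2\lesssim\|\varpi f_x\|_2$ for odd $f$, also with the weight $\jp x\varpi$. Lemma \ref{lem-free}(a) and (\ref{GN}) thus give
\[
[\jp x\varpi(U,\nabla U)]_{0,N}\lesssim\eps .
\]
The function $ZU$ solves the same equation with source $ZG_\pm(t,x)+(ZG_\pm)(t,-x)$. By Lemmas \ref{lem-cubic} and \ref{lem-free}(b), $[\varpi(ZU,\nabla ZU)]_{0,0}\lesssim\eps$. Apply $t\partial_x=Z-x\partial_t$ to $U$, $U_t$ and $U_x$, and express $U_{tt}$ by the equation. This bounds $t\partial_x(U,\nabla U)$ locally. Using oddness again, we get
\[
[\varpi(U,\nabla U)]_{1,1}\lesssim\eps .
\]

\emph{Local decay.} Take cutoffs $\tilde\chi_\pm$ equal to $1$ for $\pm x\ge1$ and to $0$ for $\pm x\le0$. Put $\eta^1=\sum_\pm(\partial_t+A_0)(\tilde\chi_\pm U_\pm)$. Then
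\[
(\partial_t-A_0)\eta^1=G_++G_-+F^1,\qquad F^1=-\sum_\pm(2\tilde\chi_\pm'\partial_xU_\pm+\tilde\chi_\pm''U_\pm).
\]
For $(j,n)=(1,1)$ and $(0,N)$ we have shown that $[\varpi\eta^1]_{j,n}+[\varpi^{-1}F^1]_{j,n}\lesssim\eps$.

Let $\Pi_*$ be the symplectic projection at $\psi_*(t)$, and let $\mathcal V_*=\cN'(\psi_*)-\Pi_*$. By the orthogonality of $\eta$ and the closeness of $\Psi[p(t)]$ to $\psi_*$, we have $\hat F=\mathcal V_*\hat\eta+F^2$ with
\[
[\varpi^{-1}F^2]_{j,n}\lesssim\eps+\eps^{1/2}[\varpi\eta]_{j,n}.
\]
Thus $(\partial_t-A_0-\mathcal V_*)(\hat\eta-\eta^1)=\mathcal V_*\eta^1+F^2-F^1$. In the rotating frame this is the equation of Lemma \ref{lem-loc} at the frequency $\Omega(T)$. It follows that
\[
[\varpi\eta]_{1,1}+[\varpi\eta]_{0,N}\lesssim\eps .
\]

\emph{The other norms.} The energy inequality
\[
\frac d{dt}\|\hat\eta\|_{H^N}^2\lesssim\|\varpi^{-1}\hat F\|_{H^N}\|\varpi\hat\eta\|_{H^N}+\|G_++G_-\|_{H^N}\|\hat\eta\|_{H^N}
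\]
gives $\|\eta\|_{H^N}\lesssim\eps t^b$. By (\ref{comm}), the source for $(Z-\frac12\sigma_3)\hat\eta$ is
\[
(Z+\tfrac12\sigma_3)(G_++G_-)+\partial_x(t\hat F)+x\hat F_t+\tfrac12\sigma_3\hat F .
\]
The group $e^{tA_0}$ is a sum of the two groups $e^{\pm it\jp\partial}$ composed with multipliers of order zero. Lemma \ref{lem-free}(b) and (c) therefore give $\|\eta\|_{\sX_t}+\|\zeta\|_{\sX_t}\lesssim\eps t^b$. So $\cE\lesssim\eps$. With Lemma \ref{lem-pt} and (\ref{locdec}), this improves (\ref{boot}) and proves the proposition.\qed

\subsection{Proof of Theorem \ref{thm-main}(iii)}

We first control the wedge $|t|\le1+|x|/2$. For large $R$, the part of the wedge with $|x|\sim R$ depends only on data with $|x|\sim R$. There both $\psi$ and the soliton are $O(R^{-2})$, so the Gronwall factor in the local $H^N$ energy estimates is $\exp(CR^{-3})$. The remaining compact part is covered by continuous dependence. Hence $\psi$ exists in the wedge, and there $\psi-e^{i\omega t}\Psi_\omega$ and its first derivatives are $O(\eps\jp x^{-2})$. The same estimates hold on tilted lines. Summing them over dyadic $R$, we see that the boost of $\psi$ by a rapidity $\beta_0=O(\eps)$ has data as in Proposition \ref{prop-boot}. These data depend continuously on $\beta_0$ in $H^1$.

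The initial modulated rapidity is $\beta(0)=\beta_0+O(\eps)$. Choose an interval of $\beta_0$ on which $|\beta(0)|\le\frac32\eps^{3/2}$, with the values $\pm\frac32\eps^{3/2}$ at the endpoints. Let $I_\pm$ be the set of those $\beta_0$ for which, at some time $t_1$,
\[
|\beta(t)|<2\eps^{3/2}\jp t^{-3/2}\ \text{ on }[0,t_1],\qquad\pm\beta(t_1)>\eps^{3/2}\jp{t_1}^{-3/2}.
\]
Both sets are relatively open and nonempty. They are disjoint, because by (\ref{locdec}) the variation of $\beta$ after $t_1$ is $O(\eps^2\jp{t_1}^{2b-2})$ as long as Proposition \ref{prop-boot} applies. So some $\beta_0$ belongs to neither set. In that frame the hypothesis on $\beta$ never fails. The a priori bounds then continue the solution and its decomposition to all $t\ge0$.

By (\ref{locdec}), $p(t)$ differs from the parameters of an exact soliton $\psi_\infty$ by $O(\eps^2\jp t^{2b-1})$. Hence $\psi-\psi_\infty$ and its first derivatives are $O(\eps\jp t^{-1/2})$ in the boosted frame. Return to the original frame. For $|x|\le2t+2$ the quantities $\jp t$ in the two frames are comparable, and elsewhere the wedge estimate applies. This gives the $W^{1,\infty}$ bound. Integrating over the two regions gives $\|\psi-\psi_\infty\|_{H^1}\lesssim\eps$. Since $\psi_\infty(t)$ stays within $O(\eps)$ of $\mathcal O$, the proof is complete.\qed

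\appendix
\section{Local decay for the linearized flow}

We prove Lemma \ref{lem-loc}. Put $\tilde\cH=\cH+i\Pi$ and $\tilde{\mathcal V}=\mathcal V+i\Pi$. For $\Im\lambda\le0$, the equation $\tilde\cH X=\lambda X$ has no nonzero outgoing solution. Indeed, applying $\Pi$ gives $(\cH+i-\lambda)\Pi X=0$, so $\Pi X=0$. Then $\cH X=\lambda X$, and (S) gives $X=0$.

Let $R_0(\lambda)$ be the resolvent of $\cH-\mathcal V$. Its blocks are obtained from the kernel
\[
(D-E)^{-1}(x,x')=\tfrac12e^{-\nu|x-x'|}\big(\nu^{-1}(\sigma_1+E)-i\sigma_3\operatorname{sgn}(x-x')\big)
\]
and its analogue for $\bar D$. We construct $\mathcal M(\lambda)=\varpi(\tilde\cH-\lambda)^{-1}\varpi$ by solving $X=R_0(F-\tilde{\mathcal V}X)$ with $\varpi X\in L^2$. Away from the thresholds this is a Fredholm equation of index zero, with trivial kernel. Where one or both $\nu_j$ vanish, we treat them as independent variables and remove the rank-one poles with additional scalar unknowns, as in (\ref{fesh}). The extended system is again invertible, and it is holomorphic in the $\nu_j$. All of this is uniform for nearby frequencies.

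For large $|\lambda|$ we have $\nu_j=i\lambda+O(1)$, and $\varpi R_0\Pi\varpi^{-1}=O(1/\lambda)$ because $\Pi$ has smooth range. Split $\varpi R_0\mathcal V\varpi^{-1}=T_++T_-$ according to the sign of $x-x'$. These are Volterra operators, so $\|T_\pm^n\|\le C^n/(n-1)!$. In $T_\pm T_\mp$ the integral over the middle variable has exponent $\pm(\nu_j+\nu_l)$, and one integration by parts gives $O(1/\lambda)$. Thus a fixed power of $T_++T_-$ is small, and the inverse is uniformly bounded.

Consequently $\mathcal M$ is bounded and continuous in $\Im\lambda\le0$ and holomorphic inside. On the real axis, $\|\mathcal M'\|\lesssim1+\sum|\lambda-\lambda_*|^{-1/2}$, where $\lambda_*$ runs over the thresholds $\pm1\pm\omega$. By the Paley--Wiener theorem, the Fourier transform in time of $\varpi X$ is $i\mathcal M$ applied to that of $\varpi^{-1}F$. For $|\tau|\le\frac12$,
\[
\int\|(\mathcal M(\lambda+\tau)-\mathcal M(\lambda))f(\lambda)\|^2d\lambda\lesssim\tau^2\big|\log|\tau|\big|\,\|f\|^2_{L^2\cap L^\infty}.
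\]
By the difference characterization of $H^s$, the symbol $\mathcal M$ is a multiplier on $H^s(\R;L^2)$ for $\frac12<s<1$. Therefore
\[
\|\jp t^s\varpi X\|_{L^2L^2}\lesssim\|\jp t^s\varpi^{-1}F\|_{L^2L^2}\qquad\text{for }s=0\text{ and }s=1-b/2 .
\]
By causality this holds on every interval $[0,t]$. Dyadic summation shows that $[f]_{1,0}$ is equivalent to $\sup_t\jp t^{-b/2}\|\jp\tau^{1-b/2}f\|_{L^2(0,t;L^2)}$. This proves the lemma for $n=0$. For $n>0$, apply it to $\tilde\cH^lX$ with $l\le n$ and use ellipticity.\qed

\section{Estimates for the free flow}

We prove Lemma \ref{lem-free}. Plancherel's theorem in time gives the Kato smoothing estimate
\begin{equation}\label{kato}
\sup_x\|e^{\pm is\jp\partial}f\|_{L^2_s}\lesssim\|(\jp k/|k|)^{1/2}\hat f\|_2 .
\end{equation}
This proves (a). On $[0,t]$, frequencies $|k|\le1/t$ can instead be treated by the Cauchy--Schwarz inequality, so $\sup_x\|e^{\pm is\jp\partial}f\|_{L^2(0,t)}\lesssim\|f\|_{\sY_t}$. We also use that the multiplier $q(k)e^{-\tau k^2\pm is\jp k}$ is uniformly bounded on $L^1$ for $\tau\ge\max(1,s)$ and $s\ge0$. Indeed, after removal of the factor $e^{\pm is}$ and rescaling of $k$ by $\sqrt\tau$, the symbol is bounded in $H^1$.

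For (b), write $I=q(\partial)\big(B+\int_1^te^{\pm i(t-s)\jp\partial}R(s)\,ds\big)$. The term $B$ is handled by (\ref{Y1}) and by $t^{-3/5}\in L^2(1,\infty)$. By (\ref{Y1}), $\int_1^t\|R(s)\|_{\sY_t}ds\lesssim\Lambda t^b$, which gives the $\sY_t$ bound and the local bound. For $s\le t-1$ we have $P_t=e^{\tau\partial_x^2}P_s$ with $\tau\ge t-s\ge1$. These times contribute at most a constant times $\int_1^t\|P_sR\|_1ds\lesssim\Lambda t^{b/2}$ to $\|P_tI\|_1$. The times $s\ge t-1$ contribute $O(t^{1/2}\Lambda t^{b-1})$ in $L^1(-t,t)$.

For (c), the source $F_2$ lies in $L^1_t(L^1\cap L^2)$, so (\ref{Y1}) and the $L^1$ multiplier bound apply. For $\partial_x(tF_1)$, the dual of (\ref{kato}) bounds the $\sY_t$ norm by $\|s\varpi^{-1}F_1\|_{L^2(0,t;H^1)}$, because the derivative supplies the factor $|k|$ at low frequencies. Finally, this source contributes
\[
\|P_tI\|_1\lesssim K\int_0^ts\|F_1\|_1ds\lesssim t^{-1/2+\delta+b}[\varpi^{-1}F_1]_{1,1}.
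\]
This completes the proof.\qed

\end{document}
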